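\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Multiplicative functions and horocycle flows]{Sharp disjointness of multiplicative functions from horocycle flows, without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every compact quotient of $SL_2(\R)$, we bound the correlation of a horocycle orbit with a bounded multiplicative function by $O(N/\log N)$, which is sharp. This gives a rate in the theorem of Bourgain, Sarnak and Ziegler, and equidistribution along products of two primes, for all uniform lattices. The proof extends the differencing technique of Venkatesh and Katz to products of two horocycle flows.
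\end{abstract}
\maketitle

\section{Introduction}
Let $G=SL_2(\R)$, let $\Gamma\le G$ be a uniform lattice, and let $\nu$ be the invariant probability measure on $X=G/\Gamma$. We write
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
One of the central known cases of Sarnak's conjecture on the M\"obius function $\mu$ concerns the horocycle flow $x\mapsto u_tx$.

\begin{thm}[Bourgain--Sarnak--Ziegler \cite{BSZ}]\label{thm:BSZ}
For every $f\in C(X)$ and every $x\in X$ one has $\sum_{n\le N}\mu(n)f(u_nx)=o(N)$.
\end{thm}

The proof uses a bilinear criterion, going back to K\'atai \cite{Katai}, to pass to the correlations of $f(u_{pn}x)$ with $f(u_{qn}x)$. These are ergodic averages on $X\times X$, and they are evaluated by Ratner's classification of joinings \cite{RatnerJ}. The argument gives no rate. A rate is what one needs in order to sample the orbit along arithmetic sets of density zero, the main goal being the primes (see \cite[\S5.1.1]{FKL}). Estimates for a single orbit lead only to results on almost primes and to upper bounds along primes \cite{SarnakUbis,McAdam}.

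For \emph{arithmetic} lattices, Lindenstrauss, Mohammadi and Wang \cite{LMW} proved a polynomially effective equidistribution theorem on $X\times X$; see \cite{LMY} for products of more factors. Building on it, Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} showed that if $\Gamma$ is a uniform arithmetic lattice or $SL_2(\mathbb Z)$, then every non-periodic orbit equidistributes along the products of two primes. These works rest on a closing lemma which uses the algebraic nature of $\Gamma$, and so they reach only countably many hyperbolic surfaces. For a general uniform lattice, as far as we know, no rate in Theorem~\ref{thm:BSZ} was available and equidistribution along products of two primes was open.

Our first main theorem settles both problems. We fix a right-invariant Riemannian metric $d$ on $G$, use the same letter for the metric induced on $X$, and put $\|f\|=\sup|f|+\mathrm{Lip}(f)$. Throughout, implied constants depend only on the lattices.

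\begin{thm}\label{thm:mult}
Let $\Gamma\le G$ be any uniform lattice. For every Lipschitz function $f$ on $X$ with $\int f\,d\nu=0$, every $x\in X$, every multiplicative function $\psi$ with $|\psi|\le1$ and every $N\ge2$,
\begin{equation}\label{eq:mult}
\Big|\sum_{n\le N}\psi(n)f(u_nx)\Big|\ll\frac{N}{\log N}\,\|f\|.
\end{equation}
Moreover, there is $\delta=\delta(\Gamma)>0$ such that the sum is $O(N^{1-\delta}\|f\|)$ if $\psi$ is supported on integers with no prime factor exceeding $N^\delta$.
\end{thm}

This is the analogue of the bound of Montgomery and Vaughan \cite{MV77} for minor arc rotations, and it appears to be new for arithmetic lattices too. It is best possible. Indeed, suppose $\|f\|=1$, put $\psi(p)=\overline{f(u_px)}$ for the primes $N/2<p\le N$, and let $\psi$ vanish at all other prime powers. The mean of the resulting sum over $x\in X$ is $\|f\|_2^2\,(\pi(N)-\pi(N/2))$.

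We say that an orbit equidistributes along finite sets $\mathcal A_N$ if the uniform probability measures on $(u_nx)_{n\in\mathcal A_N}$ converge to $\nu$.

\begin{cor}\label{cor:main}
Let $\Gamma$ be any uniform lattice and let $x\in X$.
\begin{enumerate}
\item For every Lipschitz $f$ we have $\sum_{n\le N}\mu(n)f(u_nx)\ll\|f\|N/\log N$.
\item For each $k\ge2$, the orbit of $x$ equidistributes along the integers $n\le N$ with exactly $k$ prime factors. For Lipschitz $f$ the error is $O_k(\|f\|(\log\log N)^{1-k})$.
\item There is $A=A(\Gamma)$ such that the orbit of $x$ equidistributes along the $y$-smooth integers $n\le N$, whenever $y\ge(\log N)^A$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), subtract the mean of $f$ and use the prime number theorem. For (2), let $\Omega(n)$ count prime factors with multiplicity, write $e(t)=e^{2\pi it}$, and apply \eqref{eq:mult} to $\psi(n)=e(t\,\Omega(n))$. Integrating against $e(-kt)$ over $[0,1]$ gives
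\[
\sum_{n\le N,\ \Omega(n)=k}f(u_nx)\ll\frac N{\log N}\|f\|\qquad\text{if }\int f\,d\nu=0,
\]
while by Landau's theorem the number of terms is $\asymp_k N(\log\log N)^{k-1}/\log N$. For (3), let $\psi$ be the indicator of the $y$-smooth integers. If $y>N^\delta$, there are $\gg N$ of them up to $N$ and \eqref{eq:mult} suffices. Otherwise there are at least $N^{1-1/A-o(1)}$ of them, and the second assertion of Theorem~\ref{thm:mult} suffices for $A=2/\delta$. For the counting results see \cite[Chapter~7]{MVbook}.
\end{proof}

We do not make Ratner's classification effective for all lattices. It turns out to be enough to show that a joining of two horocycle flows, whatever it is, is quantitatively disjoint from rotations. This is our second main theorem. It has no hypothesis on the lattices or on the points.

\begin{thm}\label{thm:twisted}
Let $\Gamma_1,\Gamma_2\le G$ be uniform lattices and let $X_i=G/\Gamma_i$. There is $\delta>0$ such that for every Lipschitz function $\Phi$ on $X_1\times X_2$, all $x_i\in X_i$, all $\xi\ne0$ and all $T\ge1$,
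\[
\Big|\frac1T\int_0^T\Phi(u_tx_1,u_tx_2)\,e(\xi t)\,dt\Big|\ll(1+|\xi|^{-1})\,T^{-\delta}\,\|\Phi\|.
\]
\end{thm}

The method also handles the frequency $\xi=0$, under a diophantine condition.

\begin{defn}
The lattices $\Gamma_1,\Gamma_2$ are \emph{separated} if there is $B>0$ such that $|\tr\gamma_1-\tr\gamma_2|\gg(1+|\tr\gamma_1|)^{-B}$ for all non-central $\gamma_1\in\Gamma_1$ and all $\gamma_2\in\Gamma_2$.
\end{defn}

\begin{thm}\label{thm:equi}
If $\Gamma_1,\Gamma_2$ are separated uniform lattices, then there is $\delta>0$ such that for every Lipschitz $\Phi$, all $x_i\in X_i$ and all $T\ge1$,
\[
\Big|\frac1T\int_0^T\Phi(u_tx_1,u_tx_2)\,dt-\int\Phi\,d(\nu_1\times\nu_2)\Big|\ll T^{-\delta}\|\Phi\|.
\]
For every closed hyperbolic surface $\Sigma_1$ and Lebesgue almost every closed hyperbolic surface $\Sigma_2$ of any given genus, the corresponding lattices are separated.
\end{thm}

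Our starting point is the technique of Venkatesh \cite{Venkatesh}, in the iterated form which Katz \cite{Katz} used to prove quantitative disjointness of nilflows from horospherical flows. Katz multiplies $f$ by one of its translates and subtracts the mean, which is a decaying matrix coefficient. He then applies the twisted estimate already available to the resulting function, at a cost polynomial in the translation. We use this step with a translation which varies slowly in time, namely the shear between two nearby orbits. It shows that nearby orbits are almost orthogonal, even after twisting. An induction on the length of the orbit, in place of the degree of the nilflow, then shows that only boundedly many orbits can correlate with any given bounded weight. This may be viewed as a quantitative form of the finiteness of fibres in \cite{RatnerJ}, where the use of shearing originates. Finally, the geodesic flow turns one correlation at a non-zero frequency into many, which is impossible. No classification of invariant measures is used.

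\begin{rem}
Equidistribution along the primes is the case $k=1$ of Corollary~\ref{cor:main}(2). There our bound has the same order as the trivial one, and the problem remains open. We do not treat non-uniform lattices, for which Theorem~\ref{thm:twisted} fails on periodic orbits. We also do not know whether Theorem~\ref{thm:equi} holds for all pairs of lattices with no commensurable conjugates.
\end{rem}

\subsection*{Structure of the paper}
The bound on the number of orbits which correlate with a weight is stated and proved in \S\ref{sec:finite}. Theorems~\ref{thm:twisted} and~\ref{thm:equi} are derived from it in \S\ref{sec:twisted} and \S\ref{sec:equi}. Theorem~\ref{thm:mult} is proved in \S\ref{sec:mult}, which does not depend on \S\ref{sec:equi}.

\section{Proof of the quantitative finiteness theorem}\label{sec:finite}
The letters $C$ and $c$ denote large and small positive constants, which depend only on the lattices and may change from line to line. The identity of $G$ is denoted by $I$, and $\vol$ is Haar measure on $G$. We have $a_su_ta_{-s}=u_{e^st}$ and $a_sv_ra_{-s}=v_{e^{-s}r}$. As maps of $X$, the elements $u_t$ and $a_s$ have Lipschitz constants $O((1+|t|)^2)$ and $O(e^{|s|})$.

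We need three known estimates. There is $\kappa=\kappa(\Gamma)\in(0,1/4]$ such that for every Lipschitz $f$ with $\int f\,d\nu=0$, all $x\in X$, all $s,\xi\in\R$ and all $T\ge1$,
\begin{align}
\Big|\frac1T\int_0^Tf(u_tx)\,dt\Big|&\ll T^{-\kappa}\|f\|,\label{eq:E}\\
\Big|\int f(u_sy)\overline{f(y)}\,d\nu(y)\Big|&\ll(1+|s|)^{-\kappa}\|f\|^2,\label{eq:M}\\
\Big|\frac1T\int_0^Tf(u_tx)e(\xi t)\,dt\Big|&\ll T^{-\kappa}\|f\|.\label{eq:V}
\end{align}
The first is due to Burger \cite{Burger} and the second to Ratner \cite{RatnerM}; one passes from Sobolev norms to the Lipschitz norm by smoothing, at the cost of decreasing $\kappa$. The third is \cite[Lemma~3.1]{Venkatesh}, and follows from the first two by van der Corput's inequality. We also use the Remez inequality: if $q\ne0$ is a real polynomial of degree at most $2$ and $J$ is an interval, then
\begin{equation}\label{eq:Remez}
\big|\{t\in J:|q(t)|\le\varepsilon\sup\nolimits_J|q|\}\big|\ll\varepsilon^{1/2}|J|.
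\end{equation}

For the rest of this section, fix $f$ with $\int f\,d\nu=0$ and $\|f\|\le1$. A \emph{weight} is a measurable function $w:\R\to\C$ with $|w|\le1$. For an interval $J$ put
\[
S^w_J(y)=\sup_{\xi\in\R}\Big|\frac1{|J|}\int_Jw(t)f(u_ty)e(\xi t)\,dt\Big|.
\]

\begin{thm}[Quantitative finiteness]\label{thm:finite}
Let $w$ be a weight, $H\ge1$ and $0<\eta\le1$. Then $\nu\{S^w_{[0,H]}\ge\eta\}\ll\eta^{-C}H^{-3}$. Moreover, the set $a_{-\log H}\{S^w_{[0,H]}\ge\eta\}$ is covered by $O(\eta^{-C})$ balls of radius $1/H$.
\end{thm}

Define
\[
\mathcal N(H,\eta)=\max\Big(1,\ H^3\sup_w\nu\{S^w_{[0,H]}\ge\eta\}\Big).
\]
We begin with two observations. First, $u_ta_{\log H}=a_{\log H}u_{t/H}$, so
\begin{equation}\label{eq:lip}
z\mapsto f(u_ta_{\log H}z)\ \text{ is $O(H)$-Lipschitz for }0\le t\le H.
\end{equation}
Take a maximal $c\eta/H$-separated subset of $a_{-\log H}\{S^w_{[0,H]}\ge\eta\}$. The balls of radius $c\eta/(2H)$ about its points are disjoint, and by \eqref{eq:lip} they lie in $a_{-\log H}\{S^w_{[0,H]}\ge\eta/2\}$. Hence the number of balls of radius $1/H$ needed to cover $a_{-\log H}\{S^w_{[0,H]}\ge\eta\}$ is
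\begin{equation}\label{eq:cover}
\ll\eta^{-3}\mathcal N(H,\eta/2).
\end{equation}
So it suffices to prove that $\mathcal N(H,\eta)\ll\eta^{-C}$.

Second, $S^w_{[0,H]}\le\frac1H\int_0^HS^w_{[\tau,\tau+L]}\,d\tau+2L/H$. Suppose that $L\le\eta H/8$, and put
\[
E=\{S^w_{[0,H]}\ge\eta\},\qquad E_\tau=E\cap\{S^w_{[\tau,\tau+L]}\ge\eta/2\}.
\]
Then each point of $E$ lies in $E_\tau$ for a proportion at least $\eta/4$ of $\tau\in[0,H]$, and so
\begin{equation}\label{eq:windows}
\frac1H\int_0^H\nu(E_\tau)\,d\tau\ge\frac\eta4\,\nu(E).
\end{equation}

Near the identity we use the coordinates $g(p,s,r)=v_ra_su_p$, in which Haar measure is comparable to Lebesgue measure. A direct computation gives
\begin{equation}\label{eq:shear}
u_t\,g(p,s,r)=\begin{pmatrix}1+rt&0\\r&(1+rt)^{-1}\end{pmatrix}a_s\,u_{\phi(t)},\qquad\phi(t)=p+\frac{e^{-s}t}{1+rt}.
\end{equation}
For $L\ge1$ and $0<\rho\le1/2$ let
\[
Q(L,\rho)=\{g(p,s,r):|p|\le\rho,\ |s|\le\rho/L,\ |r|\le\rho/L^2\}.
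\]
This set has volume $\asymp\rho^3L^{-3}$. Put $\theta=\kappa/16$.

\begin{lem}[Key Lemma]\label{lem:key}
Let $H\ge1$, let $L=H^{1-\theta}$, and let $J\subset[-H,H]$ be an interval of length $H$. For $g_i=g(p_i,s_i,r_i)\in Q(L,1/2)$ put
\[
D(g_1,g_2)=\max\big(|p_1-p_2|,\ H|s_1-s_2|,\ H^2|r_1-r_2|\big).
\]
Then for all $y\in X$ and $\xi\in\R$,
\[
\Big|\frac1H\int_Jf(u_tg_1y)\overline{f(u_tg_2y)}\,e(\xi t)\,dt\Big|\ll(1+D(g_1,g_2))^{-\kappa}.
\]
\end{lem}
\begin{proof}
Let $\sigma_i(t)=p_i-s_it-r_it^2$. For $|t|\le H$ we have $|s_i|,|r_it|\le\frac12H^{-1+2\theta}$, so \eqref{eq:shear} gives
\[
f(u_tg_iy)=f(u_{t+\sigma_i(t)}y)+O(H^{-1+4\theta}).
\]
In the same range $|\sigma_i|\ll H^{2\theta}$ and $|\sigma_i'|\ll H^{-1+2\theta}$.

Cut $J$ into intervals of length between $H^{1/2}$ and $2H^{1/2}$. Let $J_0$ be one of them, and fix $t_0\in J_0$. On $J_0$, the product $f(u_tg_1y)\overline{f(u_tg_2y)}$ equals $h(u_ty)+O(H^{-1/2+2\theta})$, where $h$ is the differentiated function
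\[
h=(f\circ u_{\sigma_1(t_0)})\cdot\overline{(f\circ u_{\sigma_2(t_0)})}.
\]
We have $\|h\|\ll H^{4\theta}$. With $q=\sigma_1-\sigma_2$, the estimate \eqref{eq:M} gives $|\int h\,d\nu|\ll(1+|q(t_0)|)^{-\kappa}$. Applying \eqref{eq:V} to $h-\int h\,d\nu$, we obtain
\[
\Big|\frac1{|J_0|}\int_{J_0}h(u_ty)e(\xi t)\,dt\Big|\ll H^{4\theta-\kappa/2}+(1+|q(t_0)|)^{-\kappa}.
\]
Since $q$ varies by $O(1)$ on $J_0$, the quantity in the lemma is
\[
\ll H^{-\kappa/4}+\frac1H\int_{-H}^H(1+|q(t)|)^{-\kappa}\,dt.
\]
Write $D=D(g_1,g_2)$. We have $\sup_{[-H,H]}|q|\asymp D$ and $\kappa\le1/4$, so the second term is $O((1+D)^{-\kappa})$ by \eqref{eq:Remez}. The same is true of the first term, because $D\le H^{2\theta}\le H^{1/4}$.
\end{proof}

\begin{lem}\label{lem:induction}
For $H\ge1$ and $0<\eta\le1$ we have $\mathcal N(H,\eta)\ll\eta^{-C}H^{1/4}$.
\end{lem}
\begin{proof}
Let $L=H^{1-\theta}$. We first show that for every weight $w$, every $y\in X$ and every $J$ as in Lemma~\ref{lem:key},
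\begin{equation}\label{eq:local}
\vol\{g\in Q(L,1/2):S^w_J(gy)\ge\eta\}\ll\eta^{-C}H^{-3}.
\end{equation}
Choose $D_0\asymp\eta^{-2/\kappa}$ so that the bound in Lemma~\ref{lem:key} is at most $\eta^2/2$ when $D\ge D_0$. Let $g_1,\dots,g_n$ belong to the set in \eqref{eq:local}, with $D(g_i,g_j)\ge D_0$ for $i\ne j$. There are frequencies $\xi_i$ and unimodular constants $\epsilon_i$ such that the functions $F_i(t)=\epsilon_if(u_tg_iy)e(\xi_it)$ satisfy $\frac1H\int_JwF_i\ge\eta$. By Cauchy--Schwarz,
\[
(n\eta)^2\le\frac1H\int_J\Big|\sum_iF_i\Big|^2\le n+\frac{n^2\eta^2}2,
\]
so $n\le2\eta^{-2}$. Taking a maximal such family, we cover the set by $2\eta^{-2}$ boxes of volume $O(D_0^3H^{-3})$. This proves \eqref{eq:local}.

Next we claim that
\begin{equation}\label{eq:recursion}
\mathcal N(H,\eta)\ll\eta^{-C}\,\mathcal N(H^{1-\theta},\eta/4).
\end{equation}
If $\eta<8H^{-\theta}$, this follows from $\mathcal N(H,\eta)\le H^3$. Otherwise $L\le\eta H/8$. Given a weight $w$, \eqref{eq:windows} provides $\tau\in[0,H]$ with $\nu(E_\tau)\ge\eta\nu(E)/4$. With $w'=w(\tau+\cdot)$ and $J=[-\tau,H-\tau]$ we have
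\[
u_\tau E_\tau=\{S^{w'}_J\ge\eta\}\cap\{S^{w'}_{[0,L]}\ge\eta/2\}.
\]
Let $Q=Q(L,c\eta)$. For $g\in Q$, the element $a_{-\log L}\,g\,a_{\log L}$ is within $O(c\eta/L)$ of $I$. So by \eqref{eq:lip}, if $c$ is small and $gy\in u_\tau E_\tau$, then $S^{w'}_{[0,L]}(y)\ge\eta/4$. Together with \eqref{eq:local}, this gives
\begin{align*}
\vol(Q)\,\nu(E_\tau)&=\int_X\vol\{g\in Q:gy\in u_\tau E_\tau\}\,d\nu(y)\\
&\ll\eta^{-C}H^{-3}L^{-3}\,\mathcal N(L,\eta/4).
\end{align*}
Since $\vol(Q)\asymp\eta^3L^{-3}$, the claim follows.

Finally, fix $j$ with $3(1-\theta)^j\le1/4$. Apply \eqref{eq:recursion} $j$ times, and then use the trivial bound $\mathcal N(H',\cdot)\le H'^{\,3}$.
\end{proof}

To remove the factor $H^{1/4}$, we use the fact that two orbits are seldom close unless they stay together throughout. This is a simple instance of the linearization argument of Dani and Margulis \cite{DM}.

\begin{lem}\label{lem:diagonal}
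For $R\ge1$ there is a set $V_R\subset G$ with $\vol(V_R)\ll R^{-3}$ and the following property. If $z,z'\in X$ and $z'\notin V_Rz$, then for all $\varepsilon>0$,
\[
\big|\{t\in[0,R]:d(u_tz,u_tz')\le\varepsilon\}\big|\ll\varepsilon^{1/2}R.
\]
\end{lem}
\begin{proof}
Let $|\cdot|_\infty$ denote the largest absolute value of an entry of a matrix. By compactness there is a small $\rho_0>0$ such that $h\mapsto hy$ is injective on $\{|h-I|_\infty\le\rho_0\}$ for every $y\in X$. Put
\[
P_g(t)=|u_tgu_{-t}-I|_\infty,\qquad V_R=\{g:P_g<\rho_0\text{ on }[0,R]\}.
\]
The entries of $u_tgu_{-t}$ are polynomials of degree at most $2$, and the upper right one is $g_{12}+(g_{22}-g_{11})t-g_{21}t^2$. So for $g\in V_R$, the local coordinates $g_{12}$, $g_{22}-g_{11}$ and $g_{21}$ are $O(1)$, $O(R^{-1})$ and $O(R^{-2})$. This gives the volume bound.

Now let $z'\notin V_Rz$. We may assume that $\varepsilon$ is small. As $g$ ranges over the countably many solutions of $gz=z'$, the sets $\{t\in[0,R]:P_g(t)<\rho_0\}$ are pairwise disjoint, by the choice of $\rho_0$. None of them is all of $[0,R]$, so on each connected component $J$ we have $\sup_JP_g=\rho_0$. By \eqref{eq:Remez}, applied to an entry which attains this supremum,
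\[
|\{t\in J:P_g(t)\le C\varepsilon\}|\ll\varepsilon^{1/2}|J|.
\]
If $d(u_tz,u_tz')\le\varepsilon$, then $P_g(t)\le C\varepsilon$ for one of these $g$. Summing over the disjoint intervals $J$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $L=(2/\eta)^{C_0}$, where the constant $C_0$ is chosen below. If $H<8L/\eta$, then $\mathcal N(H,\eta)\le H^3$ is bounded by a power of $2/\eta$, as required. So assume that $L\le\eta H/8$, fix a weight, and let $E,E_\tau$ be as in \eqref{eq:windows}.

By \eqref{eq:cover} and Lemma~\ref{lem:induction}, each set $a_{-\log L}u_\tau E_\tau$ is covered by at most $n=C_1\eta^{-C_1}L^{1/4}$ balls of radius $1/L$, where $C_1$ does not depend on $C_0$. Say that a pair $(y,y')\in E\times E$ is \emph{close at time} $\tau$ if
\[
d\big(u_{\tau/L}\,a_{-\log L}y,\ u_{\tau/L}\,a_{-\log L}y'\big)\le2/L.
\]
By Cauchy--Schwarz, the pairs which are close at time $\tau$ have measure at least $\nu(E_\tau)^2/n$. By \eqref{eq:windows}, the average of this over $\tau\in[0,H]$ is at least $\eta^2\nu(E)^2/(16n)$.

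On the other hand, apply Lemma~\ref{lem:diagonal} with $R=H/L$ and $\varepsilon=2/L$. For each $y$, and for all $y'$ outside a set of measure $O(L^3H^{-3})$, the pair $(y,y')$ is close for a proportion $O(L^{-1/2})$ of the times $\tau\in[0,H]$. Therefore
\[
\frac{\eta^{2+C_1}}{L^{1/4}}\,\nu(E)^2\ll\frac{\nu(E)^2}{L^{1/2}}+\frac{L^3}{H^3}\,\nu(E).
\]
If $C_0$ is large enough, the first term on the right can be absorbed into the left-hand side. We get $\nu(E)\ll\eta^{-2-C_1}L^4H^{-3}\ll\eta^{-C}H^{-3}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:twisted}}\label{sec:twisted}
We start with a reduction which also serves for Theorem~\ref{thm:equi}. Let $\|\Phi\|\le1$ and $0<\rho\le1$. Take a partition of unity $(\chi_i)$ on $X_1$ with $O(\rho^{-3})$ members, where $\chi_i$ is supported within distance $\rho$ of a point $z_i$ and $\|\chi_i\|\ll\rho^{-1}$. Then
\[
\Phi(x,y)=\sum_i\chi_i(x)\Phi(z_i,y)+O(\rho).
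\]
Taking $\rho$ to be a small negative power of $T$, we see that it suffices to treat products $f_1(x)f_2(y)$ with $\|f_i\|\le1$. If $f_2$ is constant, the two theorems follow from \eqref{eq:V} and \eqref{eq:E}, together with $|\int_0^Te(\xi t)\,dt|\le|\xi|^{-1}$. So we may also assume that $\int f_2\,d\nu_2=0$.

\begin{proof}[Proof of Theorem~\ref{thm:twisted}]
For $H\ge1$ and $0<\eta\le1$ put
\begin{gather*}
A(x,y,\xi)=\frac1H\int_0^Hf_1(u_tx)f_2(u_ty)e(\xi t)\,dt,\\
b(\xi,\eta)=(\nu_1\times\nu_2)\{(x,y):|A(x,y,\xi)|\ge\eta\}.
\end{gather*}
Fix $x$, and apply Theorem~\ref{thm:finite} to $f_2$ with the weight $w(t)=f_1(u_tx)$. The points $y$ for which $|A(x,y,\xi)|\ge\eta$ for some $\xi$ form a set of measure $O(\eta^{-C}H^{-3})$. For each of them, Plancherel's theorem bounds the measure of the set of such $\xi$ by $\eta^{-2}H^{-1}$. Thus
\begin{equation}\label{eq:total}
\int_\R b(\xi,\eta)\,d\xi\ll\eta^{-C}H^{-4}.
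\end{equation}

Since $u_ta_s=a_su_{e^{-s}t}$, a change of variable shows that for $|s|\le1$,
\[
A(a_sx,a_sy,e^{-s}\xi)=A(x,y,\xi)+O(|s|),
\]
uniformly in $H$ and $\xi$. As $a_s$ preserves both measures, it follows that $b(\xi,\eta)\le b(e^{-s}\xi,\eta/2)$ for $|s|\le c\eta$. These frequencies $e^{-s}\xi$ fill an interval of length $\gg\eta|\xi|$. So \eqref{eq:total} gives, for every individual $\xi\ne0$,
\[
b(\xi,\eta)\ll\eta^{-C}|\xi|^{-1}H^{-4}.
\]

Fix $\xi\neq0$ and let $\Psi(x)=\max_y|A(x,y,\xi)|$. If $\Psi(x)\ge\eta$, then by \eqref{eq:lip} we have $|A(x,y,\xi)|\ge\eta/2$ on a set of $y$ of measure $\gg\eta^3H^{-3}$. Hence
\[
\nu_1\{\Psi\ge\eta\}\ll\eta^{-3}H^3\,b(\xi,\eta/2)\ll\eta^{-C}|\xi|^{-1}H^{-1}.
\]
Choosing $\eta=H^{-1/(C+1)}$, we obtain $\int\Psi\,d\nu_1\ll(1+|\xi|^{-1})H^{-c}$.

The function $\Psi$ lives on $X_1$ alone, and $\|\Psi\|\ll H^2$. By \eqref{eq:E},
\begin{align*}
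\Big|\frac1T\int_0^Tf_1(u_tx_1)f_2(u_tx_2)e(\xi t)\,dt\Big|&\le\frac1T\int_0^T\Psi(u_tx_1)\,dt+\frac{2H}T\\
&\ll(1+|\xi|^{-1})H^{-c}+H^2T^{-\kappa}.
\end{align*}
The choice $H=T^{\kappa/3}$ completes the proof.
\end{proof}

As a consequence, discrete and continuous averages on the product always agree up to a power saving, whether or not they equidistribute.

\begin{cor}\label{cor:sampling}
There is $\delta>0$ such that for all $\Phi,x_1,x_2$ as in Theorem~\ref{thm:twisted} and all $T\ge0$,
\[
\sum_{1\le n\le T}\Phi(u_nx_1,u_nx_2)=\int_0^T\Phi(u_tx_1,u_tx_2)\,dt+O\big((1+T)^{1-\delta}\|\Phi\|\big).
\]
\end{cor}
\begin{proof}
We may assume that $\|\Phi\|\le1$ and $T\ge1$. For an integer $K\ge2$, integrate $\Phi(u_tx_1,u_tx_2)$ over $[0,T]$ against the Fej\'er kernel $\sum_{|k|<K}(1-|k|/K)e(kt)$. The function $\Phi(u_tx_1,u_tx_2)$ is $O(1)$-Lipschitz in $t$, so the result differs from the sum by $O(1+TK^{-1}\log K)$. By Theorem~\ref{thm:twisted}, it differs from the integral by $O(KT^{1-c})$. Take $K\asymp T^{c/2}$.
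\end{proof}

\section{Proof of Theorem~\ref{thm:equi}}\label{sec:equi}
By the reduction in \S\ref{sec:twisted}, we may take $\Phi(x,y)=f_1(x)f_2(y)$ with $\|f_i\|\le1$ and $\int f_2\,d\nu_2=0$.

\begin{proof}[Proof of the estimate]
Let $T$ be large, $R=\lfloor T^{1/(B+3)}\rfloor$ and $H=T/R$. Consider the renormalized average
\[
\tilde A(x,y)=\int_0^1f_1(a_{\log H}u_tx)\,f_2(a_{\log H}u_ty)\,dt.
\]
It has two properties. First, by Theorem~\ref{thm:finite}, for each $x$ the set $\{y:|\tilde A(x,y)|\ge\eta\}$ is covered by $O(\eta^{-C})$ balls of radius $1/H$. Second, for small $\rho$,
\begin{equation}\label{eq:diag}
|\tilde A(gx,gy)-\tilde A(x,y)|\ll\rho\qquad\text{if }d(g,I)\le\rho.
\end{equation}
This is the version for pairs of the Key Lemma of \cite{Katz}, and the proof is the same. In \eqref{eq:shear}, the factors preceding $u_{\phi(t)}$ are lower triangular, so they remain within $O(\rho)$ of $I$ after conjugation by $a_{\log H}$. On $[0,1]$ we have $\phi(t)=t+O(\rho)$ and $\phi'(t)=1+O(\rho)$, so \eqref{eq:diag} follows by a change of variable.

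Let $x=a_{-\log H}x_1$ and $y=a_{-\log H}x_2$. The average in the theorem equals $\frac1R\sum_{k=0}^{R-1}\tilde A(u_kx,u_ky)$. Suppose that its modulus is at least $\eta$. Then $|\tilde A(u_kx,u_ky)|\ge\eta/2$ for at least $\eta R/2$ values of $k$. Covering $X_1$ by balls of radius $c\eta$, we find a point $x_0$ such that, for $\gg\eta^4R$ of these values, $u_kx=g_kx_0$ with $d(g_k,I)\le c\eta$. By \eqref{eq:diag}, the points $y_k=g_k^{-1}u_ky$ satisfy $|\tilde A(x_0,y_k)|\ge\eta/4$. So $y_k$ lies in one fixed ball of radius $1/H$ for $\gg\eta^CR$ values of $k$.

With this $C$, take $\eta=R^{-1/(2C)}$. Then there are two such indices $k,l$ with $|k-l|\gg R^{1/2}$. The element $h=g_k^{-1}u_{k-l}\,g_l$ is not central, has entries $O(R)$, and satisfies
\[
hx_0=x_0,\qquad hy_l=y_k=g'y_l\quad\text{with }d(g',I)\le2/H.
\]
Thus $h$ is conjugate to some $\gamma_1\in\Gamma_1$, and $g'^{-1}h$ is conjugate to some $\gamma_2\in\Gamma_2$. We have $|\tr\gamma_1|\ll R$ and $|\tr\gamma_1-\tr\gamma_2|\ll R/H\le R^{-B-1}$. For large $T$ this contradicts separation. So the average is less than $R^{-1/(2C)}$ in modulus.
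\end{proof}

\begin{proof}[Proof that separation is typical]
Let $\ell_\alpha$ be the length function of a closed geodesic $\alpha$ on the Teichm\"uller space of the given genus. Wolf's formula \cite{Wolf} (compare \cite{Wolpert}) shows that along a Weil--Petersson geodesic, whose tangent vector is the harmonic Beltrami differential $\omega$,
\[
\ell_\alpha''\gg\int_\alpha(2-\Delta)^{-1}|\omega|^2\,ds
\]
with an absolute constant. The kernel of $(2-\Delta)^{-1}$ has a positive lower bound in terms of the diameter of the surface. So on a compact set, $\ell_\alpha''$ is bounded below along unit speed geodesics by a positive constant independent of $\alpha$.

Let $\mathcal K$ be a small compact neighbourhood which is smoothly foliated by such geodesic segments, and let constants depend on $\mathcal K$ and $\Sigma_1$. For all $\alpha$, $\lambda$ and $\varepsilon$, the subset of $\mathcal K$ on which $|\ell_\alpha-\lambda|\le\varepsilon$ has measure $O(\varepsilon^{1/2})$. Consider the pairs $(\lambda,\alpha)$ in which $\lambda\le n$ is the length of a closed geodesic on $\Sigma_1$ and $\min_{\mathcal K}\ell_\alpha\le n+1$. There are at most $e^{Cn}$ of them. By the Borel--Cantelli lemma, at almost every point of $\mathcal K$ we have $|\ell_\alpha-\lambda|>e^{-4Cn}$ for all these pairs once $n$ is large. Also, almost surely $\ell_\alpha\ne\lambda$ for every pair. Since a closed geodesic of length $\ell$ corresponds to the traces $\pm2\cosh(\ell/2)$, the lattices are separated.
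\end{proof}

\section{Proof of Theorem~\ref{thm:mult}}\label{sec:mult}
Assume that $\|f\|\le1$, $\int f\,d\nu=0$ and $N$ is large. Put $F(t)=f(u_tx)$ for $0\le t\le N$, and $F(t)=0$ otherwise. We do not identify which dilates of $F$ correlate with each other. It is enough to know that few of them do.

\begin{lem}\label{lem:dilates}
Let $\mathcal I(m,m')=\int_\R F(mt)\overline{F(m't)}\,dt$. There is $\delta_1\in(0,1)$ such that for $1\le M\le N$,
\begin{equation}\label{eq:dilates}
\sum_{M\le m,m'<2M}|\mathcal I(m,m')|\ll NM^{1-\delta_1},
\end{equation}
and for all $m,m'\in[M,2M)$ and all integers $q\ge1$,
\begin{equation}\label{eq:discrete}
\sum_{n\ge1,\ q\mid n}F(mn)\overline{F(m'n)}=\frac{\mathcal I(m,m')}q+O(MqN^{1-\delta_1}).
\end{equation}
\end{lem}
\begin{proof}
For \eqref{eq:dilates}, it suffices by symmetry to consider $m'\le m$. Fix $m$, and put $s=\log(m/m')\in[0,\log2]$. Then
\[
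\mathcal I(m,m')=\frac1m\int_0^NF(t)\,\overline{f(a_{-s}u_ta_sx)}\,dt.
\]
Call $m'$ \emph{bad} if $|\mathcal I(m,m')|\ge\eta N/m$, where $0<\eta\le1$. Cut the range of $s$ into $O(1/\eta)$ intervals $[s_0,s_0+c\eta]$. On one of them, $f\circ a_{-s}$ is uniformly within $\eta/2$ of $f_0=f\circ a_{-s_0}$, which has mean zero and norm $O(1)$. Apply Theorem~\ref{thm:finite} to a constant multiple of $f_0$, with the weight $\overline F$ and $H=N$. It shows that the points $a_{s-\log N}x$ which correspond to bad $m'$ lie in $O(\eta^{-C})$ balls of radius $1/N$.

If $c$ is small compared with the injectivity radius of $X$, these points are at mutual distance $\gg1/M\ge1/N$. So each ball contains $O(1)$ of them, and altogether there are $O(\eta^{-C})$ bad values of $m'$. The sum in \eqref{eq:dilates} is therefore $\ll N(\eta M+\eta^{-C})$. Take $\eta=M^{-1/(C+1)}$.

For \eqref{eq:discrete}, write $f(u_{mqt}x)=(f\circ a_{\log(mq)})(u_t\,a_{-\log(mq)}x)$, and similarly for $m'$. The function $(y,y')\mapsto f(a_{\log(mq)}y)\overline{f(a_{\log(m'q)}y')}$ on $X\times X$ has norm $O(Mq)$. Apply Corollary~\ref{cor:sampling} to it, with $T=N/(q\max(m,m'))$.
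\end{proof}

Put $\delta_0=\delta_1/20$. The next estimate is in the spirit of \cite{Katai,BSZ}. As in \cite{MV77}, a sieve is used in order not to lose the density of the long variable.

\begin{prop}\label{prop:bilinear}
Let $1\le M\le N^{2\delta_0}$ and $2\le z\le N^{\delta_0}$. Suppose that $|\alpha_m|,|\beta_n|\le1$, and that $\beta_n=0$ whenever $n$ has a prime factor less than $z$. Then
\[
\Big|\sum_{M\le m<2M}\ \sum_{n\ge1}\alpha_m\beta_nF(mn)\Big|\ll\frac{N}{M^{\delta_0}\log z}.
\]
\end{prop}
\begin{proof}
Selberg's sieve \cite[\S3.2]{MVbook} provides real numbers $\lambda_k$, for $k<z$, with $\lambda_1=1$ and $|\lambda_k|\le1$, such that
\[
W(n)=\Big(\sum_{k\mid n,\ k<z}\lambda_k\Big)^2=\sum_{q\mid n}w_q
\]
satisfies $0\le\sum_qw_q/q\le1/\log z$. Here $w_q=0$ for $q\ge z^2$, and $\sum_q|w_q|\le z^2$. Since $W(n)=1$ whenever $\beta_n\ne0$, the square of the sum in the proposition is at most
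\[
\Big(\sum_{n\le N/M}W(n)\Big)\Big(\sum_{n\ge1}W(n)\Big|\sum_m\alpha_mF(mn)\Big|^2\Big).
\]
The first factor is at most $N/(M\log z)+z^2\ll N/(M\log z)$. In the second, expand $W$ and the square, and apply \eqref{eq:discrete} and then \eqref{eq:dilates}. It is
\[
\ll\frac1{\log z}\sum_{m,m'}|\mathcal I(m,m')|+M^3z^4N^{1-\delta_1}\ll\frac{NM^{1-\delta_1}}{\log z},
\]
because $M^3z^4\le N^{\delta_1/2}$. Multiplying the two bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $Y=N^{\delta_0}$ and $z=N^{\delta_0^2/2}$. By the \emph{smooth part} of an integer we mean its largest divisor composed of primes less than $z$. Split the sum in \eqref{eq:mult} as $S_1+S_2$, where $S_1$ runs over the integers whose smooth part is less than $Y$.

By multiplicativity, $S_1=\sum_m\sum_n\psi(m)\psi(n)F(mn)$. Here $m<Y$ is composed of primes less than $z$, and $n$ has no such prime factor. Proposition~\ref{prop:bilinear}, applied with $M=2^j$, gives
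\[
|S_1|\ll\frac N{\log z}\sum_{j\ge0}2^{-j\delta_0}\ll\frac N{\log N}.
\]

Now take an integer counted in $S_2$. Multiply its prime factors, with multiplicity and in increasing order, until the product first reaches $Y$. This writes it uniquely as $mn$, where the largest prime factor $p$ of $m$ satisfies
\[
p<z,\qquad Y\le m<pY,\qquad n\text{ has no prime factor less than }p.
\]
Conversely, every such product has smooth part at least $Y$. If $p^i$ is the exact power of $p$ dividing $m$, then $\psi(mn)=\psi(m/p^i)\,\psi(p^in)$. So once we fix $p$, $i$ and a dyadic range for $m$, we obtain a bilinear sum with $Y\le M\le N^{2\delta_0}$. Each of these is $O(NY^{-\delta_0})$, by Proposition~\ref{prop:bilinear} with $2$ in place of $z$. There are $O(z\log^2N)$ of them, and therefore
\[
|S_2|\ll z(\log N)^2N^{1-\delta_0^2}\ll N^{1-\delta_0^2/3}.
\]
This proves \eqref{eq:mult}.

Finally, let $\delta=\delta_0^2/3$, and suppose that $\psi$ is supported on integers with no prime factor exceeding $N^\delta$. As $N^\delta<z$, only $n=1$ contributes to $S_1$, so $|S_1|\le Y$. The second assertion follows.
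\end{proof}

\end{document}
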